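\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linktoc=all]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notations}
\newtheorem{question}[thm]{Question}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\rT}{\mathrm T}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
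\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Quotients of the symplectic and contact Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we show that for every $n\geq 2$ the group of birational transformations of $\bbC^{2n}$ preserving the standard symplectic form has a free quotient of rank two. We also show that the group of birational contact transformations of $\bbP^{2n-1}$ maps onto a free product of two infinite elementary abelian $2$-groups. In particular neither group is simple, and this includes the classical group of contact Cremona transformations of the plane. The main tool is an inequality of Noether--Fano type for Hamiltonian torus actions.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

In \cite{CL}, Cantat and Lamy proved that the Cremona group $\Cr_2$ of the complex plane is not simple. Blanc, Lamy and Zimmermann \cite{BLZ} later did the same for $\Cr_n$ with $n\geq 3$. The question of simplicity also arises for the birational maps that preserve a geometric structure. Loginov and Zhang \cite{LZ} treated logarithmic volume forms. Cerveau and D\'eserti \cite{CD} treated several groups of contact transformations of $\bbP^3$, but not the group of all birational contact transformations. The main result of this article settles that case, together with its analogues in higher dimension and for the standard symplectic form. None of these groups is simple, and each has very large quotients.

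\subsection{Summary of results}

\subsubsection{The two groups:}\label{groups}
We work over $\bbC$ and fix $n\geq 2$. Let
\[
K=\bbC(x_1,\dots,x_n,\xi_1,\dots,\xi_n)
\]
be the function field of $\rT^*\bbA^n$. It carries the form $\omega=\sum d\xi_i\wedge dx_i$ and the associated Poisson bracket, with $\{\xi_i,x_j\}=\delta_{ij}$. The \textit{symplectic Cremona group} $\Symp_{2n}$ is the group of $\bbC$-automorphisms of $K$ preserving $\omega$.

The \textit{contact Cremona group} $\Cont_{2n-1}$ is the group of birational self-maps of $\bbP(\rT^*\bbA^n)$, or equivalently of $\bbP^{2n-1}$, which preserve the standard contact structure. If such a map multiplies a contact form $\alpha$ by $f$, then dividing a new variable $t$ by $f$ extends it to a map preserving $t\alpha$. In this way we identify $\Cont_{2n-1}$ with the subgroup of $\Symp_{2n}$ commuting with the scalings $\xi\mapsto\lambda\xi$, $\lambda\in\bbC^*$.

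By a \textit{system} in a field we mean a non-zero finite dimensional $\bbC$-subspace. After multiplication by an element of $K^*$, a system $V\subset K$ lies in $\bbC(x)[\xi]$ and has no common factor there. We write $\deg V$ for the largest total degree in $\xi$ of its elements. Let $V_0$ be the span of $1$, the $x_i$ and the $\xi_i$, and put
\[
\deg g:=\deg (gV_0)\qquad (g\in\Symp_{2n}).
\]
This is at most the usual degree of a birational map. The affine symplectic maps have degree $1$. So do the translations of $\rT^*\bbA^n$ by closed rational $1$-forms, and the \textit{point transformations}, that is, the cotangent lifts of the elements of $\Cr_n$. The Legendre transformation has degree $2$.

\subsubsection{Main result:}
For $\Lambda=\bbZ$ or $\bbZ/2$, let $\Lambda^{(\bbN)}$ be the direct sum of countably many copies of $\Lambda$.

\begin{thm}\label{main}
Let $n\geq 2$, let $D\geq 1$, and let $\Lambda$ be $\bbZ$ or $\bbZ/2$. There is a homomorphism to a free product
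\[
\Psi\colon \Symp_{2n}\longrightarrow \Lambda^{(\bbN)}*\Lambda^{(\bbN)}
\]
with the following properties.
\begin{enumerate}
\item $\Psi(g)=1$ whenever $\deg g\leq D$.
\item $\Psi$ is surjective. If $\Lambda=\bbZ$, it has a section.
\item If $\Lambda=\bbZ/2$, the restriction of $\Psi$ to $\Cont_{2n-1}$ is surjective.
\end{enumerate}
\end{thm}

\begin{cor}\label{maincor}
Let $n\geq 2$ and let $\Gamma$ be $\Symp_{2n}$ or $\Cont_{2n-1}$.
\begin{enumerate}
\item $\Gamma$ is neither simple nor perfect.
\item A subgroup of finite index in $\Gamma$ maps onto a free group of rank two, and every countable group embeds in a quotient of $\Gamma$.
\item For every $D$, the connected algebraic subgroups of $\Gamma$ and the elements of degree at most $D$ lie in a common normal subgroup of infinite index. For $\Symp_{2n}$ this remains true if one adds all elements of finite order.
\end{enumerate}
\end{cor}

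\subsection{Comparison with previous work}

\begin{enumerate}
\item Cerveau and D\'eserti \cite{CD} prove non-simplicity for the group of polynomial contact automorphisms of $\bbC^3$, and for the subgroup of $\Cont_3$ which fixes the Darboux form itself. Elements of these groups induce transformations of a plane, so results in dimension two apply to them. No such reduction is available for $\Cont_3$.

\item Klein conjectured that the point transformations and the Legendre transformation generate $\Cont_3$, and Gizatullin \cite{Giz} proved the version for polynomial automorphisms; see also the introduction of \cite{CD}. Our concern is with normal subgroups, about which a failure of generation says nothing by itself. Corollary \ref{maincor}, (3) shows that even the normal closure of these transformations has infinite index, in every dimension.

\item Homomorphisms from $\Cr_n$ onto free products of elementary abelian $2$-groups are constructed in \cite{BLZ} for $n\geq 3$, and homomorphisms onto free groups in \cite{BSY} for $n\geq 4$. Both papers count links in the Sarkisov program. Theorem \ref{main} has the same shape, but we do not know whether their homomorphisms are non-trivial on $\Cont_3$ or $\Symp_4$. Our proof does not use the minimal model program.

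\item The results of \cite{LZ} rest on invariants of the kind introduced by Lin and Shinder \cite{LS}. The invariant of \cite{LS} is non-zero on $\Cr_n$ for $n\geq 4$, and it can be evaluated on cotangent lifts. We therefore do not regard non-simplicity alone as the new point when $n\geq 4$. Over $\bbC$ that invariant vanishes on $\Cr_2$ and $\Cr_3$, and for $n=2,3$ we know of no earlier proof of Corollary \ref{maincor}, (1). Note also that for every $n$ our homomorphisms kill all cotangent lifts.
\end{enumerate}

\subsection{Idea of the proof}

\subsubsection{Theorem \ref{main}, (1):}
Let $T$ be a maximal torus of $\mathrm{PGL}_{n+1}$ or $\mathrm{SL}_{n+1}$, with Weyl group $G$. Since $T/G$ is rational, $K$ can be identified with the function field of $(\rT^*T)/G$. We call such an identification a chart, and the two tori give two types of charts. To a chart and a long cocharacter $v$ we attach additive functions on systems, which we call walls. The key proposition (Proposition \ref{key}) gives a lower bound for the degree of a system on which a wall vanishes. It implies that only finitely many walls separate $V_0$ from $gV_0$, that none does when $\deg g$ is small, and that walls of different types never meet. We define $\Psi(g)$ by listing in order the walls between $V_0$ and $gV_0$.

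This construction is modelled on the description of Sarkisov links and their relations by wall crossing, due to Hacon--McKernan \cite{HM} and Kaloghiros \cite{Kal} and used in \cite{BLZ}. The estimates come from comparing a valuation with the Poisson bracket, a device familiar from the work of Shestakov and Umirbaev \cite{SU}. At ramified places we also use the age computation of Ito and Reid \cite{IR}.

\subsubsection{Theorem \ref{main}, (2) and (3):}
For each $v$ we write down a transformation $\gamma_v$ which crosses exactly one wall. It translates the fibres of the moment map of $\rT^*T$ by a product of powers of linear forms, as in the Horn--Kapranov parametrization \cite{Kap}. When the linear forms are homogeneous, $\gamma_v$ is a contact transformation. The walls then have no preferred side, which is why the coefficients become $\bbZ/2$.

\section{Background and preliminary observations}

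\subsection{Recollection of heights and logarithmic orders}

\subsubsection{Heights:}\label{heights}
For systems $V,V'$, let $VV'$ be the span of all products. If $\nu$ is a valuation trivial on $\bbC$, let $\nu(V)$ be the minimum of $\nu$ on $V$. It can be computed on any spanning set, and $\nu(VV')=\nu(V)+\nu(V')$.

Let $F/F_0$ be a function field in one variable, with $\bbC\subset F_0$. For a place $p$, let $\ord_p$ be the normalized valuation and $d_p$ the degree of the residue field over $F_0$. The product formula reads $\sum_p d_p\ord_pf=0$ for $f\in F^*$. The \textit{height} of a system $V\subset F$ is
\[
\hgt_F(V):=-\sum_p d_p\ord_p(V).
\]
We use the following standard properties.
\begin{enumerate}
\item The height is additive on products, and does not change when $V$ is multiplied by an element of $F^*$.
\item Passing to a finite extension of $F$ multiplies the height by the degree.
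\item If $F=F_0(y)$ and $V$ consists of Laurent polynomials in $y$ with exponents in an interval of length $d$, then $\hgt_F(V)\leq d$.
\end{enumerate}

\subsubsection{Logarithmic orders:}\label{logorders}
Let $F$ be a finite extension of $K$ and $p$ the valuation of a prime divisor on a normal model of $F$. Choose a uniformizer $\varpi$ of the local ring $\cO_p$, and lifts $y_2,\dots,y_{2n}$ of a transcendence basis of the residue field. Let $\Omega_p$ be the free $\cO_p$-module with basis $d\log\varpi,dy_2,\dots,dy_{2n}$. It is generated by the forms $d\log f$ with $f\in F^*$, so it is independent of the choices. We always measure the order $\ord_p$ of a form or a polyvector against this lattice.
\begin{enumerate}
\item We have $\ord_p(d\log f)\geq0$ and $\ord_p(df)\geq\ord_p f$. The order of a wedge product or of a contraction is at least the sum of the orders.
\item Let $p'$ lie over $p$ in a finite extension, with ramification index $\epsilon$. Since $\varpi$ is a unit times $\varpi'^{\epsilon}$, a basis of $\Omega_p$ is a basis of $\Omega_{p'}$. Hence all orders are multiplied by $\epsilon$.
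\item If the extension is Galois, the inertia group of $p'$ is cyclic of order $\epsilon$, and acts on $(\varpi')/(\varpi')^2$ by a faithful character $\chi$. By (2), a function or a $1$-form of order $j$ which is an eigenvector for inertia has character $\chi^j$.
\end{enumerate}

\subsection{Two lattices}\label{lattices}
Let $G$ be the symmetric group on $n+1$ letters and $q=|G|$. It acts on the hyperplane $E\subset\bbR^{n+1}$ of vectors with sum zero, preserving the standard inner product. This representation is absolutely irreducible and has no invariants. As $n\geq2$, only the identity acts by a scalar.

Let $Q=E\cap\bbZ^{n+1}$ and let $Q^\vee\subset E$ be the dual lattice. Non-zero vectors of either lattice have length at least $1/2$. The group of coinvariants of $G$ is $0$ for $Q$ and $\bbZ/(n+1)$ for $Q^\vee$. We say that $(M,N)$ is of \textit{type} $1$ if it is $(Q,Q^\vee)$, and of \textit{type} $2$ if it is $(Q^\vee,Q)$. For each type we fix a basis $e_1,\dots,e_n$ of $N$, and we let $c_0$ bound the lengths of all these vectors.

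\begin{defn}
A vector $v\in N$ is \textit{general} if it is primitive and, for every $\sigma\in G$, it has a non-zero component in every eigenspace of $\sigma$ on $N_\bbC$.
\end{defn}

The set of general vectors is stable under $G$ and under $v\mapsto -v$.

\begin{lem}\label{latticelem}
\begin{enumerate}
\item There are general vectors of arbitrarily large length.
\item If $v$ is general, the $q$ lines $\bbC\sigma v$ are distinct, and a proper subspace of $N_\bbC$ contains at most $q/3$ of them.
\item There is a constant $c_1>0$ such that $\frac12\sum_{\sigma}|\pair{m}{\sigma v}|\geq c_1|m||v|$ for all $m,v\in E$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) we must avoid finitely many proper subspaces, and the primitive vector $\sum t^{i-1}e_i$ does so for all large integers $t$.

A general vector is not an eigenvector of any $\sigma\neq1$, so the lines in (2) are distinct. The real points of a proper subspace are orthogonal to some non-zero $\lambda\in E$. Choose three coordinates of $\lambda$ which are not all equal. The group permuting these coordinates splits $Gv$ into orbits of six points. Each orbit lies on a circle, in an affine plane on which $\pair{\lambda}{\cdot}$ is not constant. So at most two of its points are orthogonal to $\lambda$.

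By irreducibility the sum in (3) is positive when $|m|=|v|=1$, and we conclude by compactness.
\end{proof}

\subsection{Charts}\label{charts}
Let $(M,N)$ be of either type and let $T=\Spec\bbC[M]$, with characters $z^m$. We have $\rT^*T=T\times M_\bbC$. For $u\in N_\bbC$ let $\theta_u$ be the corresponding linear function on the second factor. Put $\theta_i=\theta_{e_i}$, and let $z_1,\dots,z_n$ be the characters given by the dual basis. We set
\[
k:=\bbC(\theta_1,\dots,\theta_n),\qquad L:=k(z_1,\dots,z_n)=\bbC(\rT^*T).
\]
The symplectic form is $\sum d\theta_i\wedge d\log z_i$. The derivation $\partial_u:=\{\theta_u,\cdot\}$ kills $k$ and satisfies $\partial_uz^m=\pair mu z^m$. We write $\partial_i=\partial_{e_i}$. The group $G$ acts by $\sigma\theta_u=\theta_{\sigma u}$ and $\sigma z^m=z^{\sigma m}$, and preserves the form.

\begin{defn}
A \textit{chart} is a $\bbC$-isomorphism $\iota\colon K\to L^G$ preserving the symplectic forms. Its type is the type of $(M,N)$.
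\end{defn}

A chart makes $L$ a Galois extension of $K$ with group $G$. We fix an algebraic closure $\overline K$, to which the bracket extends uniquely, and regard $L$ as a subfield of it.

Charts of both types exist. In type $1$, the quotient $T/G$ is open in $\bbP^n/G=\bbP(1,2,\dots,n+1)$. In type $2$, the elementary symmetric functions identify it with $\bbA^n$. So $T/G$ is rational, and over the locus where $G$ acts freely we have $(\rT^*T)/G=\rT^*(T/G)$. For $j=1,2$ we fix a chart $\iota_j$ of type $j$ given by the cotangent lift of a birational map between $T/G$ and $\bbA^n$. It carries the scaling of $\xi$ to the scaling of $\theta$.

\subsubsection{The functions attached to a chart:}
From now on we fix $\Lambda$, and for a general vector $v$ we put
\[
\ell_v:=\theta_v-c,\qquad\text{where } c=1 \text{ if }\Lambda=\bbZ,\quad c=0\text{ if }\Lambda=\bbZ/2 .
\]
Let $\ord_v$ be the valuation of $k$ along the hyperplane $\ell_v=0$. For $s\in\bbR$ we have the Gauss valuation of $k[M]$
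\[
\nu_{v,s}\Big(\sum_m f_mz^m\Big):=\min_m\big(\ord_vf_m+s\pair mv\big).
\]

Let $\iota$ be a chart and $V\subset K$ a system. Choose $f\in L^*$ such that $fV$ lies in the factorial ring $k[M]$ and has no common factor. We set
\[
V^\natural:=\prod_{\sigma\in G}\sigma(fV)=\mathrm{Norm}_{L/K}(f)\,V^q .
\]
This system lies in $k[M]^G$ and has no common factor in $k[M]$. The element $f$ is unique up to $k^*z^m$, and $z^m$ has norm $1$. So $V^\natural$ is well defined up to a factor in $k^*$, and $(VV')^\natural=V^\natural V'^\natural$ up to such a factor.

Let $P_\iota(V)\subset E$ be the convex hull of the exponents occurring in $V^\natural$. For $v$ general and $s\in\bbZ$ we define
\[
R_\iota(V):=\max_{m\in P_\iota(V)}|m|,\qquad
h_{\iota,v,s}(V):=\nu_{v,s+1}(V^\natural)-\nu_{v,s}(V^\natural)\in\bbZ .
\]
We call $V$ \textit{generating} if the ratios of its elements generate $K$. The product of a generating system with any system is generating.

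\begin{lem}\label{basic}
Write $R=R_\iota$ and $h=h_{\iota,v,s}$.
\begin{enumerate}
\item $h(VV')=h(V)+h(V')$ and $|h(V)|\leq|v|R(V)$.
\item For integers $a,b\geq 0$,
\[
\max(aR(V),bR(V'))\leq R(V^aV'^b)\leq aR(V)+bR(V').
\]
\item If $V$ is generating, then $R(V)\geq1/2$, and $\pair{\cdot}{v}$ takes both signs on $P_\iota(V)$.
\item $\nu_{\sigma v,s}(V^\natural)=\nu_{v,s}(V^\natural)$ for $\sigma\in G$, so $h_{\iota,\sigma v,s}=h_{\iota,v,s}$. If $c=0$, then $h_{\iota,-v,s}=-h_{\iota,v,-s-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Additivity holds because $\nu_{v,s}$ is a valuation. The function $s\mapsto\nu_{v,s}(V^\natural)$ is a minimum of finitely many affine functions, with slopes $\pair mv$ for $m\in P_\iota(V)$. This gives (1). The polytopes add under products. They are stable under $G$, so they contain $0$, and (2) follows.

If $P_\iota(V)=\{0\}$, the ratios of elements of $V$ lie in $k$ and $V$ is not generating. Otherwise $P_\iota(V)$ contains the orbit of a non-zero lattice vector. This orbit spans $E$ and has sum zero, which proves (3). Finally (4) holds because $V^\natural$ consists of invariants, and because $\nu_{-v,s}=\nu_{v,-s}$ when $c=0$.
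\end{proof}

\section{Proof of Theorem \ref{main}: preliminary results}

In this section we compare two charts and prove the inequality on which the construction of $\Psi$ depends.

\subsection{Rigidity of commuting charts}
We mark with a prime the objects attached to a second chart $\iota'$. We say that $\iota$ and $\iota'$ \textit{commute} if $\{\theta_i,\theta'_j\}=0$ in $\overline K$ for all $i,j$. This does not depend on the embeddings in $\overline K$, since the span of the $\theta_i$ is stable under $G$.

\begin{prop}\label{rigid}
Commuting charts $\iota$ and $\iota'$ have the same type. Moreover every function $h_{\iota',v',s'}$ is equal to some $h_{\iota,v,s}$ with $|v|=|v'|$.
\end{prop}

\begin{proof}
Let $\bar k$ be the algebraic closure of $k$ in $\overline K$. It is the common kernel of the $\partial_i$, so it contains $k'$. By symmetry it is also the algebraic closure of $k'$. As $G$ acts faithfully on $k$ we have $L=Kk$, and likewise $L'=Kk'$. Hence
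\[
\bar k(z_1,\dots,z_n)=K\bar k=\bar k(z'_1,\dots,z'_n).
\]
By the chain rule,
\begin{equation}\label{chain}
\partial'_u=\sum_i\frac{\partial\theta'_u}{\partial\theta_i}\,\partial_i ,
\end{equation}
and similarly with the charts exchanged. So the $\partial_i$ and the $\partial'_i$ span the same $\bar k$-vector space. They therefore have the same common eigenvectors in $K\bar k$, eigenvalues being taken in $\bar k$.

The logarithmic differential over $\bar k$ of a common eigenvector of the $\partial_i$ has no pole on the torus. Thus these eigenvectors are exactly the elements of the sets $\bar k^*z^m$. We obtain an isomorphism $M'\simeq M$, which we use to identify $M'$ with $M$ and $N'$ with $N$, such that
\[
z'^m=a_mz^m,\qquad a_m\in\bar k^*.
\]
Now $\partial'_u=\partial_u$, so $\theta'_u-\theta_u$ is constant by \eqref{chain}. Its trace to $K$ is zero because $\sum_\sigma\sigma u=0$. Thus $\theta'_u=\theta_u$. It follows that $k'=k$, $L'=L$ and $a_m\in k^*$.

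The action of $\mathrm{Gal}(L/K)$ on $N$ can be read off from the $\theta_u$. So the identification of $N'$ with $N$ matches the two finite groups acting on them. Comparing coinvariants, we see that the types agree. The identification is then an automorphism of $N$ normalizing $G$, and so preserves general vectors. It scales the inner product by irreducibility, and it has determinant $\pm1$. Hence it is an isometry.

The two charts have the same ring $k[M]$, and so the same systems $V^\natural$. Let $v$ be general and define $b\in N$ by $\ord_va_m=\pair mb$. Comparing the two expressions for $\omega$ gives $\sum d\theta_i\wedge d\log(z'_i/z_i)=0$. Taking the residue along $\ell_v=0$, we find that $\theta_b$ is constant on this hyperplane. As $v$ is primitive, $b=tv$ with $t\in\bbZ$. Then $\nu'_{v,s}=\nu_{v,s-t}$, and $h_{\iota',v,s}=h_{\iota,v,s-t}$.
\end{proof}

\subsection{Local estimates along a family of curves}

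\begin{defn}\label{test}
A \textit{test} is a rational function field $F=F_0(y)$ of one of the following kinds.
\begin{enumerate}[(a)]
\item $F=K$, $y=\xi_i$, and $F_0$ is generated by the other $2n-1$ coordinates.
\item $F=L'$ for a chart $\iota'$, $y=z'_i$, and $F_0=k'(z'_j:j\neq i)$.
\end{enumerate}
The \textit{boundary} places of $F/F_0$ are $y=\infty$ and, in case (b), also $y=0$. The other places are \textit{interior}.
\end{defn}

Let $\Pi$ be the Poisson bivector. An interior place is a prime divisor of the smooth symplectic variety $\rT^*\bbA^n$ or $\rT^*T'$. With the conventions of Section \ref{logorders}, the form $\omega^n$ has order $1$ there, and $\Pi$ has order at least $-1$. At a boundary place $\Pi$ has order at least $0$, as one sees from the expressions
\[
\sum_j\frac{\partial}{\partial\xi_j}\wedge\frac{\partial}{\partial x_j}
\qquad\text{and}\qquad
\sum_j\frac{\partial}{\partial\theta'_j}\wedge z'_j\frac{\partial}{\partial z'_j}.
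\]

\begin{nota}\label{places}
For the rest of this section we fix a chart $\iota$, a general vector $v$ and a test $F/F_0$.
\begin{enumerate}
\item The algebra $\widetilde F=L\otimes_KF$ is a product of Galois extensions of $F$, each containing $L$, whose degrees add up to $q$. A \textit{place} $p$ now means a place over $F_0$ of one of these factors. We write $\hgt$ for the sum of the heights over the factors.
\item The group $G$ acts on $\widetilde F$. It permutes the places and preserves $d_p$. The inertia group of $p$ over $F$ is a subgroup of $G$, of order $\epsilon_p\leq q$.
\item A place is interior or boundary according to the place of $F$ below it. We put $\beta_p=\epsilon_p$ in the first case and $\beta_p=0$ in the second. Thus $\ord_p\Pi\geq-\beta_p$ at every place, and $\ord_p\omega^n=\epsilon_p$ at interior places.
\item We put $\mu_p=\max(0,-\ord_p\theta_1,\dots,-\ord_p\theta_n)$ and $e=\sum_pd_p\mu_p$. Note that $\mu_{\sigma p}=\mu_p$.
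\item We let $S$ be the finite set of places with $\mu_p=0$ and $\ord_p\ell_v>0$.
\end{enumerate}
\end{nota}

\begin{lem}\label{local}
Let $p$ be a place.
\begin{enumerate}
\item For non-zero $u\in N_\bbC$, $a\in\bbC$ and $f\in L^*$, we have
\[
\ord_p(\partial_uf)\geq\ord_pf-\mu_p-\beta_p,\qquad \ord_p(\theta_u-a)\leq\beta_p .
\]
\item If $\mu_p>0$, then $\ord_p\ell_w\leq\mu_p$ for every general vector $w$.
\item If $p\in S$, there is an integer $s_p$ such that
\[
\ord_p(fz^m)=\ord_vf+s_p\pair mv\qquad\text{for all } f\in k^*,\ m\in M .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first inequality follows from $\partial_uf=f\,\Pi(d\theta_u,d\log f)$. For the second, choose $m$ with $\pair mu\neq0$ and take orders in
\[
\pair mu=(\theta_u-a)\,\Pi\big(d\log(\theta_u-a),d\log z^m\big).
\]

(2) By (1) we may assume $0<\mu_p<\beta_p=\epsilon_p$. Let $\chi$ be the character of inertia from Section \ref{logorders}. Some eigenvector $u$ of inertia has $\ord_p\theta_u=-\mu_p$, so $\chi^{-\mu_p}$ occurs in $N_\bbC$. This representation is real, so the non-trivial character $\chi^{\mu_p}$ occurs as well. The corresponding component of $\ell_w$ is $\theta_{w'}$, where $w'\neq0$ because $w$ is general. The order of $\theta_{w'}$ is congruent to $\mu_p$ modulo $\epsilon_p$, and is at most $\epsilon_p$ by (1). Hence it is at most $\mu_p$. Inertia preserves $\ord_p$, so $\ord_p\ell_w\leq\ord_p\theta_{w'}\leq \mu_p$.

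(3) By (1) we have $\beta_p>0$, so $p$ is interior. We proceed in three steps.

\smallskip
\noindent\textit{Claim 1: $\epsilon_p=1$.}

\noindent\textit{Proof:} Suppose not, and let $\sigma$ generate the inertia group. Let $u_1,\dots,u_n$ be a basis of $N_\bbC$ consisting of eigenvectors of $\sigma$, and write $\omega=\sum d\theta_{u_i}\wedge\eta_i$. Each $\eta_i$ is a $\bbC$-linear combination of the $d\log z_j$, and is an eigenvector with eigenvalue inverse to that of $u_i$. We have
\[
\epsilon_p=\ord_p\omega^n\geq\sum_i\big(\ord_pd\theta_{u_i}+\ord_p\eta_i\big),
\]
and all orders on the right are non-negative. If $\sigma u_i\neq u_i$, the two orders in the $i$-th term are non-zero and their sum is divisible by $\epsilon_p$. So this term is at least $\epsilon_p$. There is therefore exactly one such $i$, and the other terms vanish.

As $n\geq2$, the element $\sigma$ has non-zero invariants. The invariant component of $v$ is then non-zero, and we may take it as $u_1$. Now $\theta_{u_1}-c$ is the average of $\ell_v$ under inertia, so it has positive order. Hence $\ord_pd\theta_{u_1}>0$, a contradiction.

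\smallskip
\noindent\textit{Claim 2: the restriction of $\ord_p$ to $k$ is $\ord_v$.}

\noindent\textit{Proof:} Since $\mu_p=0$, the place has a centre on $\Spec\bbC[\theta_1,\dots,\theta_n]$, say of codimension $t$. At the centre there are local coordinates $t$ of which vanish on it. Hence $d\theta_1\wedge\dots\wedge d\theta_n$ has order at least $t$, and $1=\ord_p\omega^n\geq t$. So the centre is the hyperplane $\ell_v=0$. Moreover $\ord_p\ell_v=1$ by (1).

\smallskip
\noindent\textit{Claim 3: the vector $b\in N$ defined by $\ord_pz^m=\pair mb$ lies in $\bbZ v$.}

\noindent\textit{Proof:} By Claim 1 the form $\omega$ is regular at $p$ in the usual sense. It differs from $d\theta_b\wedge d\log\varpi$ by a regular form, so the image of $\theta_b$ in the residue field is a constant. By Claim 2, $\theta_b$ is constant on $\ell_v=0$. Thus $b$ is a multiple of the primitive vector $v$.
\end{proof}

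\begin{cor}\label{many}
We have $\sum_{p\in S}d_p\geq e/3$. The sets $\sigma S$ for $\sigma\in G$ are pairwise disjoint.
\end{cor}

\begin{proof}
A place in $\sigma S$ restricts to $\ord_{\sigma v}$ on $k$. These valuations are distinct by Lemma \ref{latticelem}, (2), so the sets are disjoint.

Let $f=\prod_\sigma\ell_{\sigma v}$. If $\mu_p=0$, then $\ord_pf$ is $1$ when $p$ lies in some $\sigma S$, and $0$ otherwise. If $\mu_p>0$, the vectors $u$ with $\ord_p\theta_u>-\mu_p$ form a proper subspace of $N_\bbC$. So at least $2q/3$ of the factors of $f$ have order $-\mu_p$. The others have order at most $\mu_p$ by Lemma \ref{local}, (2), and hence $\ord_pf\leq-q\mu_p/3$. The product formula for $f$ now gives $0\leq q\sum_{p\in S}d_p-qe/3$.
\end{proof}

\subsection{The key proposition}

\begin{prop}\label{key}
There are constants $r_0,\kappa_0>0$, depending only on $n$, with the following property. Suppose that $|v|\geq r_0$ and that some $\theta_u$ is transcendental over $F_0$. If $V\subset K$ is a system with $h_{\iota,v,s}(V)=0$ for some integer $s$, then
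\[
\hgt_F(V)\geq\kappa_0\,|v|\,R_\iota(V).
\]
\end{prop}

\begin{proof}
The hypothesis on $\theta_u$ gives $e\geq1$. Put $W=V^\natural$ and $R=R_\iota(V)$. Let $\widehat W\supset W$ be the system spanned by the individual terms $f_mz^m$ of the elements of $W$, and put
\[
\delta_p:=\ord_pW-\ord_p\widehat W\geq0 .
\]
By Section \ref{heights},
\begin{equation}\label{split}
q^2\hgt_F(V)=\hgt(W)=\hgt(\widehat W)-\sum_pd_p\delta_p .
\end{equation}

\smallskip
\noindent\textit{Claim 1: $\hgt(\widehat W)\geq c_1|v|Re/3$.}

\noindent\textit{Proof:} Choose a non-zero term $\phi=fz^m\in\widehat W$ with $|m|=R$. By the product formula,
\begin{equation}\label{positive}
\hgt(\widehat W)=\sum_pd_p\big(\ord_p\phi-\ord_p\widehat W\big),
\end{equation}
and every summand is non-negative. For $\sigma\in G$ and $t\in\bbR$ set
\[
\psi_\sigma(t):=\nu_{\sigma v,t}(\phi)-\nu_{\sigma v,t}(W).
\]
This function is convex and non-negative. Lemma \ref{basic}, (4) gives $h_{\iota,\sigma v,s}(V)=0$, so
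\[
\psi_\sigma(s+1)-\psi_\sigma(s)=\pair m{\sigma v}.
\]
If this number is positive, then $\psi_\sigma(t)\geq\pair m{\sigma v}$ for all $t\geq s+1$. If it is negative, then $\psi_\sigma(t)\geq-\pair m{\sigma v}$ for all $t\leq s$. The numbers $\pair m{\sigma v}$ have sum zero. Hence for every \textit{integer} $t$,
\[
\sum_\sigma\psi_\sigma(t)\geq\frac12\sum_\sigma|\pair m{\sigma v}|\geq c_1|v|R .
\]
By Lemma \ref{local}, (3), for $p\in S$ the summand of \eqref{positive} at $\sigma p$ is $d_p\psi_\sigma(s_p)$, and $s_p$ is an integer. The claim now follows from Corollary \ref{many}.

\smallskip
\noindent\textit{Claim 2: $\delta_p\leq2nc_0R(\mu_p+\beta_p)$ for every $p$.}

\noindent\textit{Proof:} For an exponent $m$ of $W$, the numbers $\pair m{e_i}$ are integers of absolute value at most $c_0R$. By Lagrange interpolation, each term of an element of $W$ is obtained from that element by applying a polynomial in $\partial_1,\dots,\partial_n$, with complex coefficients and of degree at most $2nc_0R$. Now apply Lemma \ref{local}, (1).

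\smallskip
\noindent\textit{Claim 3: if $\mu_p=0$ and $\beta_p\leq1$, then $\delta_p=0$.}

\noindent\textit{Proof:} By Claim 2 we may assume that $p$ is interior and unramified. Then $\Pi$ and the $\theta_i$ are regular at $p$, so the $\partial_i$ preserve $\cO_p$. If they all preserve its maximal ideal, they never lower the order of a function, and the interpolation above gives $\delta_p=0$.

Otherwise some $\partial_i\varpi$ is a unit. Then $\partial_i$ lowers by exactly one the order of every function of non-zero order. Each $fz^m$ with $f\in k^*$ is an eigenvector of $\partial_i$ with constant eigenvalue, so it has order zero. Thus $\ord_p\widehat W=0$, and $p$ has a centre on $\Spec k[M]$, hence on $\rT^*T$. The form $\omega^n$ generates the regular forms of top degree both on $\rT^*T$ and at $p$. So the map to $\rT^*T$ is \'etale at $p$, and the centre is a prime of $k[M]$ of height one. As $W$ has no common factor, $\ord_pW=0$. This proves Claim 3.

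\smallskip
It remains to add up. By Claim 2, the places with $\mu_p>0$ contribute at most $2nc_0R(q+1)e$ to $\sum d_p\delta_p$. By Claim 3, any other place with $\delta_p\neq0$ has some $\sigma\neq1$ in its inertia group, and is then a zero of $\theta_{\sigma v-v}$. The zeros of this non-zero function have the same total degree as its poles, which is at most $e$. So these places have total degree at most $qe$, and they contribute at most $2nc_0Rq^2e$. From \eqref{split} we get
\[
q^2\hgt_F(V)\geq eR\Big(\frac{c_1|v|}3-2nc_0(q^2+q+1)\Big).
\]
We may take $r_0=12nc_0(q^2+q+1)/c_1$ and $\kappa_0=c_1/(6q^2)$.
\end{proof}

The two kinds of test give two consequences.

\begin{cor}\label{keycor}
There is a constant $\kappa>0$, depending only on $n$, such that the following holds whenever $|v|\geq r_0$ and $h_{\iota,v,s}(V)=0$.
\begin{enumerate}[(a)]
\item $\deg V\geq\kappa|v|R_\iota(V)$.
\item $R_{\iota'}(V)\geq\kappa|v|R_\iota(V)$ for every chart $\iota'$ which does not commute with $\iota$.
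\end{enumerate}
\end{cor}

\begin{proof}
(a) Suppose that $\theta_1$ is algebraic over $\bbC(x)$. Then $\partial_1$ is a combination of the $\partial/\partial\xi_i$ with coefficients algebraic over $\bbC(x)$. After a linear change of the $\xi_i$ with such coefficients, it becomes $\partial/\partial\xi_1$. But $\partial_1z_1=z_1$, and no non-zero algebraic function of $\xi_1$ is equal to its own derivative. So $\theta_1$ is transcendental over $\bbC(x)$, and $\partial\theta_1/\partial\xi_i\neq0$ for some $i$. Proposition \ref{key} applies to the test with $y=\xi_i$, for which $\hgt_F(V)\leq\deg V$.

(b) We have $\partial'_i\theta_j\neq0$ for some $i,j$, so Proposition \ref{key} applies to the test with $y=z'_i$. We compute the height using the system $V^\natural$ of the chart $\iota'$. Section \ref{heights}, (3) gives $q\hgt_F(V)\leq2c_0R_{\iota'}(V)$.
\end{proof}

\section{Proof of Theorem \ref{main}, (1)}

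\begin{nota}\label{radius}
Let $\cX$ be the orbit of $V_0$ under $\Symp_{2n}$. It consists of generating systems. We fix $r\geq r_0$ so large that the following conditions hold.
\begin{enumerate}
\item $\kappa r>4D$. In particular $\kappa r>4$.
\item $\kappa r>4R_{\iota_j}(V_0)$ for $j=1,2$.
\item For each of the charts $\iota_1,\iota_2$, choose a basis of $V_0^\natural$. Then $\ord_wf=0$ for every non-zero coefficient $f\in k$ of a basis element and every general $w$ with $|w|\geq r$.
\end{enumerate}
The last condition can be met because these coefficients have finitely many zeros and poles, and a given hyperplane is $\ell_w=0$ for at most two primitive $w$.
\end{nota}

\subsection{Walls}

\begin{defn}
A \textit{wall} is a triple $H=(j,|v|,h_{\iota,v,s})$, where $\iota$ is a chart of type $j$, the vector $v$ is general with $|v|\geq r$, and $s\in\bbZ$. The last entry is regarded as a function on the systems in $K$. When $\Lambda=\bbZ/2$, it is taken up to sign. We call $j$ the type of $H$.
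\end{defn}

A wall \textit{vanishes} on $V$ if its function $h$ does, and it \textit{separates} $V$ from $V'$ if $h(V)h(V')<0$. Since $h_{\iota g^{-1},v,s}(gV)=h_{\iota,v,s}(V)$, the group $\Symp_{2n}$ permutes the walls and preserves their first two entries.

\begin{lem}\label{cross}
If two walls vanish on the same generating system $V$, then any charts defining them commute. In particular the walls have the same type.
\end{lem}

\begin{proof}
If the charts $\iota,\iota'$ did not commute, two applications of Corollary \ref{keycor}, (b) would give $R_{\iota}(V)\geq4R_{\iota'}(V)\geq16R_\iota(V)$. This is impossible since $R_\iota(V)>0$. The types agree by Proposition \ref{rigid}.
\end{proof}

\begin{lem}\label{finite}
\begin{enumerate}
\item No wall vanishes on an element of $\cX$.
\item If $\deg g\leq D$, no wall separates $V_0$ from $gV_0$.
\item Two elements of $\cX$ are separated by only finitely many walls.
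\end{enumerate}
\end{lem}

\begin{proof}
If a wall vanished on $V_0$, Corollary \ref{keycor}, (a) would give $1\geq\kappa r/2>2$. Part (1) follows by translating.

Suppose that $h=h_{\iota,v,s}$ defines a wall separating $V_0$ from $gV_0$. Put
\[
d=\deg g,\qquad a=|h(gV_0)|,\qquad b=|h(V_0)| .
\]
Then $h$ vanishes on $U=V_0^a(gV_0)^b$. Corollary \ref{keycor}, (a) and Lemma \ref{basic} give
\[
a+bd=\deg U\geq\kappa|v|\max\big(aR_\iota(V_0),\,bR_\iota(gV_0)\big).
\]
The first entry of the maximum shows that $a+bd\geq2a$, so $a\leq bd$. The second then shows that $\kappa|v|R_\iota(gV_0)\leq2d$. Using Lemma \ref{basic} again, we find
\begin{equation}\label{bounds}
\kappa|v|\leq4d,\qquad \kappa a\leq2d .
\end{equation}
The first inequality proves (2).

Translating by $g^{-1}$, the same argument gives $\kappa b\leq2\deg(g^{-1})$. So for fixed $g$ only finitely many systems $U$ arise. Fix one of them. By Lemma \ref{cross} and Proposition \ref{rigid}, all walls vanishing on $U$ can be defined by a single chart $\iota$. By \eqref{bounds}, those which separate $V_0$ from $gV_0$ involve only finitely many $v$. For fixed $v$, the function $s\mapsto\nu_{v,s}(U^\natural)$ is a minimum of finitely many affine functions, with slopes of both signs. Hence $h_{\iota,v,s}(U)=0$ for only finitely many $s$. This proves (3).
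\end{proof}

\subsection{Construction of the homomorphism}
For $j=1,2$, let $I_j$ be the set of lengths at least $r$ of general vectors in type $j$. It is countably infinite by Lemma \ref{latticelem}, (1). We put
\[
\Phi:=\Lambda^{(I_1)}*\Lambda^{(I_2)}\simeq\Lambda^{(\bbN)}*\Lambda^{(\bbN)} ,
\]
written multiplicatively. For a wall $H=(j,|v|,h)$, let $[H]$ be the basis element of the $j$-th factor indexed by $|v|$. Walls of the same type give commuting elements.

Let $V,V'\in\cX$ and let $H$ separate them. Let $t_H\in(0,1)$ be the zero of $(1-t)h(V)+th(V')$, and let $\varepsilon_H=\pm1$ be the sign of $h(V)$. We define
\[
\Psi(V,V'):=\prod_H[H]^{\varepsilon_H}\in\Phi ,
\]
where the product runs over the separating walls in order of increasing $t_H$. The product is finite by Lemma \ref{finite}. When $\Lambda=\bbZ/2$ the sign is ambiguous but has no effect. Walls with the same $t_H$ vanish on a common system $V^aV'^b$, so by Lemma \ref{cross} their order does not matter. Clearly
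\[
\Psi(V',V)=\Psi(V,V')^{-1},\qquad\Psi(gV,gV')=\Psi(V,V').
\]

\begin{prop}\label{cocycle}
For $V_1,V_2,V_3\in\cX$ we have
\[
\Psi(V_1,V_2)\Psi(V_2,V_3)\Psi(V_3,V_1)=1.
\]
\end{prop}

\begin{proof}
Let $\Delta$ be the standard $2$-simplex. A wall defines an affine function on $\Delta$, whose values at the vertices are the non-zero integers $h(V_i)$. Its zero set is either empty or a chord joining interior points of two sides. The product in question is the word obtained by going once around $\partial\Delta$ and recording the endpoints of the chords. Each wall with a chord occurs exactly twice in this word, and its two letters are inverse to each other.

Suppose that the occurrences of two walls interlace. Then their chords meet, possibly at an endpoint, and they have a common point with rational coordinates. So both walls vanish on a product $V_1^{a_1}V_2^{a_2}V_3^{a_3}$ with non-negative exponents, not all zero. By Lemma \ref{cross} their letters commute.

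Now take a wall whose two occurrences are closest together. A wall occurring between them occurs there only once, so it interlaces with the chosen one. The two letters of the chosen wall can therefore be moved together and cancelled. Induction on the number of chords finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (1)]
Put $\Psi(g):=\Psi(V_0,gV_0)$. By Proposition \ref{cocycle},
\[
\Psi(gg')=\Psi(V_0,gV_0)\Psi(gV_0,gg'V_0)=\Psi(g)\Psi(g').
\]
So $\Psi\colon\Symp_{2n}\to\Phi$ is a homomorphism. It is trivial on the elements of degree at most $D$ by Lemma \ref{finite}, (2).
\end{proof}

\section{Proof of Theorem \ref{main}, (2) and (3)}

\subsection{Transformations crossing a single wall}
Fix $j\in\{1,2\}$ and identify $K$ with $L^G$ by the chart $\iota=\iota_j$. For a general vector $v$, let $\gamma_v$ be the automorphism of the $k$-algebra $k[M]$ given by
\[
\gamma_v(z^m):=z^m\prod_{\sigma\in G}\ell_{\sigma v}^{\pair m{\sigma v}} .
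\]

\begin{lem}\label{gamma}
The automorphisms $\gamma_v$ induce pairwise commuting elements of $\Symp_{2n}$. If $c=0$, these elements lie in $\Cont_{2n-1}$.
\end{lem}

\begin{proof}
The formula shows that the $\gamma_v$ commute with each other and with $G$. We have
\[
\gamma_v(\omega)=\omega+\sum_\sigma d\theta_{\sigma v}\wedge d\log\ell_{\sigma v}=\omega .
\]
If $c=0$, the product defining $\gamma_v(z^m)$ is homogeneous in $\theta$ of degree $\pair m{\sum\sigma v}=0$. So $\gamma_v$ commutes with the scaling of $\theta$, which is the scaling of $\xi$ by the choice of $\iota_j$.
\end{proof}

\begin{prop}\label{value}
If $|v|\geq r$, then $\Psi(\gamma_v)$ is the basis element of $\Lambda^{(I_j)}$ indexed by $|v|$.
\end{prop}

\begin{proof}
We have $(\gamma_vV_0)^\natural=\gamma_v(V_0^\natural)$, so $P_\iota(\gamma_vV_0)=P_\iota(V_0)$. Consider a wall separating $V_0$ from $\gamma_vV_0$, defined by a chart $\iota'$. It vanishes on some $U=V_0^a(\gamma_vV_0)^b$ with $a,b>0$. If $\iota'$ did not commute with $\iota$, Corollary \ref{keycor}, (b) and Lemma \ref{basic} would give
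\[
(a+b)R_\iota(V_0)\geq R_\iota(U)\geq\kappa rR_{\iota'}(U)\geq\kappa r\,\frac{a+b}4 .
\]
This contradicts Notations \ref{radius}, (2). By Proposition \ref{rigid}, the wall is therefore of the form $(j,|w|,h_{\iota,w,s})$.

If the hyperplane $\ell_w=0$ is none of the hyperplanes $\ell_{\sigma v}=0$, then $\gamma_v$ preserves the valuations $\nu_{w,s}$, and the wall does not separate. So $w\in Gv$ if $c=1$, and $w\in\pm Gv$ if $c=0$. By Lemma \ref{basic}, (4) we may take $w=v$ without changing the wall.

By Notations \ref{radius}, (3), we have
\[
\nu_{v,s}(V_0^\natural)=\min_{m\in P_\iota(V_0)}s\pair mv .
\]
Lemma \ref{basic}, (3) now shows that $h_{\iota,v,s}(V_0)$ is positive for $s\leq-1$ and negative for $s\geq0$. On the other hand $\nu_{v,s}\circ\gamma_v=\nu_{v,s+1}$, so
\[
h_{\iota,v,s}(\gamma_vV_0)=h_{\iota,v,s+1}(V_0).
\]
Thus exactly one wall separates $V_0$ from $\gamma_vV_0$, namely $(j,|v|,h_{\iota,v,-1})$. Its function is positive on $V_0$.
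\end{proof}

\subsection{End of the proof and the corollary}

\begin{proof}[Proof of Theorem \ref{main}, (2) and (3)]
For each $j$ and each element of $I_j$, choose a general vector $v$ of that length. By Proposition \ref{value}, the corresponding $\gamma_v$ map to the standard generators of $\Phi$. Hence $\Psi$ is surjective. If $\Lambda=\bbZ$, they define a section, since those of the same type commute. If $\Lambda=\bbZ/2$, they lie in $\Cont_{2n-1}$ by Lemma \ref{gamma}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
By Theorem \ref{main}, both groups map onto $(\bbZ/2)^2*\bbZ/2$, and this gives (1). The kernel of $(\bbZ/2)^2*\bbZ/2\to(\bbZ/2)^3$ is free of rank three \cite[I.1.3]{Se}. Every countable group embeds in a quotient of a free group of rank two \cite{HNN}, and this property passes from a subgroup of finite index to the whole group \cite{Ne}. This proves (2).

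For (3), take the kernel of $\Psi$, with $\Lambda=\bbZ$ for $\Symp_{2n}$ and $\Lambda=\bbZ/2$ for $\Cont_{2n-1}$. By the Kurosh subgroup theorem, an abelian subgroup of $\Phi$ is infinite cyclic or is conjugate into a factor. So $\Phi$ has no non-trivial divisible abelian subgroup, and it is torsion free when $\Lambda=\bbZ$. A connected complex algebraic group is generated by its analytic one-parameter subgroups, which are divisible. It therefore has trivial image in $\Phi$.
\end{proof}

Our walls give no integer valued invariant of contact transformations. We leave the following question open.

\begin{question}
Is there a non-trivial homomorphism $\Cont_3\to\bbZ$?
\end{question}

\end{document}
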